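\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\tA}{\widetilde A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[The dimension of the Hofstadter butterfly]{Quantitative global theory at criticality and the Hausdorff dimension of the Hofstadter butterfly}
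\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every frequency, the spectrum of the critical almost Mathieu operator has Hausdorff dimension between $c$ and $\frac12-c$, where $c>0$ is an absolute constant. This disproves the one-half conjecture and establishes the positivity predicted by Bellissard. Positivity holds for every frequency whose continued fraction denominators grow at most exponentially, in particular for the golden mean. In contrast, for almost every frequency the density of states measure has dimension zero. The proofs use complexified Aubry duality, and Jensen's formula on strips that shrink with the scale, to measure growth that is invisible to Lyapunov exponents.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The dimension of the critical spectrum}

Let $\alpha\in(0,1)\setminus\Q$ and $x\in\T=\R/\Z$. The critical almost Mathieu operator, or Harper's model, acts on $\ell^2(\Z)$ by
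\begin{equation}\label{amo}
(H_{\alpha,x}u)_n=u_{n+1}+u_{n-1}+2\cos2\pi(x+n\alpha)u_n .
\end{equation}
Its spectrum $\Sigma_\alpha$ does not depend on $x$. The sets $\Sigma_\alpha$ are the slices of the Hofstadter butterfly. They have zero Lebesgue measure \cite{last,ak}, so their size has to be measured by a dimension.

Numerics and the scaling of the total bandwidth at rational frequencies \cite{thouless,tk} led to the conjecture that $\dimH\Sigma_\alpha=\frac12$ for almost every $\alpha$. Wilkinson and Austin \cite{wa} later gave numerical and heuristic evidence for a value below $\frac12$. Bellissard conjectured that the dimension is almost surely equal to a constant in $(0,\frac12]$. See \cite{hlqz,jk} for this history.

Jitomirskaya and Krasovsky \cite{jk} proved that $\dimH\Sigma_\alpha\le\frac12$ for all irrational $\alpha$, extending a result of Last \cite{last}. The dimension vanishes for frequencies that are very well approximable \cite{ls,alsz}. Helffer, Liu, Qu and Zhou \cite{hlqz} proved that it is positive on a dense set of frequencies. That set has measure zero, because their argument rests on the semiclassical analysis of \cite{hs} and needs all but finitely many partial quotients to be large. As far as we know, neither $0$ nor $\frac12$ had been excluded for a typical frequency. We exclude both.

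\begin{Theorem}\label{main}
There is an absolute constant $c>0$ such that, for Lebesgue almost every $\alpha$,
$$
c\le\dimH\Sigma_\alpha\le\frac12-c .
$$
\end{Theorem}

The lower bound is arithmetic and explicit. Write $\alpha=[a_1,a_2,\dots]$, let $p_k/q_k$ be the convergents, and put
$$
\ell(\alpha)=\limsup_{k\to\infty}\frac{\ln q_k}{k}.
$$

\begin{Theorem}\label{lower}
For every irrational $\alpha$ we have $\dimH\Sigma_\alpha\ge\dfrac1{1800\,\ell(\alpha)}$.
\end{Theorem}

\begin{Remark}
The number $\ell(\alpha)$ is finite for almost every $\alpha$ and for every $\alpha$ of bounded type, such as the golden mean. Some condition on $\alpha$ is necessary by \cite{ls,alsz}. The constant is not optimized.
\end{Remark}

\begin{Remark}
We do not prove the remaining part of Bellissard's conjecture, that the dimension is almost surely constant. Our strict upper bound uses large partial quotients and does not apply to the golden mean.
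\end{Remark}

\subsection{Quantitative global theory at criticality}

Let $L(E,y)$ be the Lyapunov exponent of \eqref{amo} at energy $E$ and phase $x+iy$, and write $L(E)=L(E,0)$. Avila's global theory \cite{avila} sorts the spectral energies of an analytic one-frequency operator into subcritical, critical and supercritical ones according to the function $y\mapsto L(E,y)$. Ge, Jitomirskaya, You and Zhou \cite{gjyz} computed this function from the dual Lyapunov exponents by their multiplicative Jensen's formula. Their approach has led to sharp results on Cantor spectrum, on arithmetic transitions and on the regularity of the density of states \cite{gj,gjy1,gjy2}.

By \cite{gjyz}, an energy is critical exactly when $L(E)$ and the smallest dual exponent both vanish. For \eqref{amo}, Jensen's formula becomes
\begin{equation}\label{jensen}
L(E,y)=2\pi|y|,\qquad E\in\Sigma_\alpha .
\end{equation}
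The right side depends on neither $E$ nor $\alpha$. The fine structure of $\Sigma_\alpha$ is therefore decided by subexponential growth. The next two theorems describe that regime for all irrational frequencies.

Let $N$ be the integrated density of states and $\nu=dN$. For $E\in\Sigma_\alpha$ let
$$
d(E)=\liminf_{r\to0}\frac{\ln\nu([E-r,E+r])}{\ln r}
$$
be the local H\"older exponent of $N$. We write $\|s\|=\operatorname{dist}(s,\Z)$ for real $s$.

\begin{Theorem}\label{arith}
There is an absolute constant $K$, and for every $s\in(0,1)$ a constant $C_s$, with the following property. If $\alpha$ is irrational, $E\in\Sigma_\alpha$ and $d(E)>s$, then for all large $n$
$$
\sum_{k<n:\ \|q_kN(E)\|\le1/4}a_{k+1}\le C_s\ln q_{n+K}.
$$
\end{Theorem}

The centers of the bands at frequency $p_k/q_k$ correspond to $\|q_kN(E)\|=\frac12$. So $N$ can be H\"older at $E$ only if, at most of the large partial quotients, $E$ stays in the middle part of a band. The second result gives the typical size of the region where $L$ is small.

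\begin{Theorem}\label{sum}
There is an absolute constant $C$ such that, for every irrational $\alpha$ and every $0<\e<\frac12$,
$$
\big|\{E\in\R:L(E)\le\e\}\big|\le C\e .
$$
\end{Theorem}

Section \ref{appl} contains two further consequences, and Section \ref{ideas} explains the method. After the preliminaries in Section \ref{pre}, we prove Theorem \ref{lower} in Section \ref{sec:lower} and Theorem \ref{sum} in Section \ref{sec:sum}. Sections \ref{sec:frame} and \ref{sec:arith} lead to Theorem \ref{arith}. The other results, including Theorem \ref{main}, are derived in Section \ref{remain}. The proof of one lemma is postponed to Section \ref{sec:adiabatic}.

\section{Other applications}\label{appl}

\subsection{The density of states}
At non-critical coupling and Diophantine frequency, the integrated density of states of the almost Mathieu operator is $\frac12$-H\"older \cite{aj}. At critical coupling the typical behavior is the opposite.

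\begin{Corollary}\label{dos}
For almost every $\alpha$, the measure $\nu$ is carried by a set of Hausdorff dimension zero, and $N$ is not H\"older continuous on any open interval that meets $\Sigma_\alpha$. For these $\alpha$ and almost every $x$, all spectral measures of $H_{\alpha,x}$ are carried by the same zero-dimensional set.
\end{Corollary}

Thus the positive dimension in Theorem \ref{main} comes from energies that the density of states does not see.

\subsection{A multifractal bound}
Theorem \ref{sum} gives a refinement, and a short new proof, of the bound of \cite{jk}.

\begin{Corollary}\label{multi}
For every irrational $\alpha$ and $s\in(0,1)$,
$$
\dimH\{E\in\Sigma_\alpha:d(E)\le s\}\le s,\qquad \dimH\{E\in\Sigma_\alpha:d(E)\ge s\}\le1-s .
$$
In particular $\dimH\Sigma_\alpha\le\frac12$.
\end{Corollary}

\section{Our approach}\label{ideas}

The proofs have three ingredients.

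\begin{enumerate}
\item \emph{Complexified duality and the large sieve.} As in \cite{gjyz}, we apply Aubry duality off the real axis. We do so at $y=+\infty$, where \eqref{amo} has two formal Bloch solutions. Solutions of this kind also underlie the monodromization method of Buslaev and Fedotov \cite{bf}. Their Fourier coefficients are the orthonormal polynomials $\psi_n$ of a half-line Jacobi matrix. The transfer matrices are real on the real axis, and this gives quadratic identities between the $\psi_n$ with small $n$ and those with large $n$. The large sieve turns the identities into growth of $\sum_{n<q_k}\psi_n^2$ by a definite factor every eleven scales. So the spectral measure of the Jacobi matrix has positive dimension.

\item \emph{Weak links.} Jitomirskaya and Krasovsky \cite{jk} saw that in the chiral gauge the critical operator has arbitrarily small hopping terms, at which it can be cut. We combine this with the Thouless formula and the weak type inequality for the Hilbert transform. The result is Theorem \ref{sum}, which leaves only the energies with $d(E)$ close to $\frac12$ to be considered.

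\item \emph{Holomorphic frames at scale $q_k$.} We factorize a Lyapunov metric on the boundary of the strip $|y|<1/q_k$. This conjugates the cocycle to one whose first $q_k$ iterates are uniformly bounded. Jensen's formula bounds the degree of the conjugacy by the increment of a single monotone function of the scale. If the increment is small compared with $a_{k+1}$, then \eqref{jensen} forces the trace of the $q_k$-th iterate to be nearly a pure cosine, and then $\|q_kN(E)\|$ is close to $\frac12$. The exceptional role of the band center is familiar from semiclassical analysis \cite{hs}. The point here is that nothing is assumed about the other partial quotients.
\end{enumerate}

The third ingredient proves Theorem \ref{arith}. Typical partial quotients have infinite mean, so that theorem confines $N(E)$ to a set of dimension less than one whenever $d(E)>\frac14$. This is the source of the gain over $\frac12$.

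\section{Preliminaries}\label{pre}

\subsection{Continued fractions}
We have $q_{k+1}=a_{k+1}q_k+q_{k-1}$. Hence $q_{k+2}\ge2q_k$ and $q_{k+9}\ge55q_k$. Moreover,
\begin{equation}\label{cf}
|q_k\alpha-p_k|<\frac1{q_{k+1}},\qquad \|n\alpha\|>\frac1{2q_k}\quad\text{for }0<|n|<q_k .
\end{equation}
For almost every $\alpha$, we have $\frac1k\ln q_k\to\ell_0=\pi^2/(12\ln2)$, and each positive integer $a$ occurs among the partial quotients with frequency $\log_2\big(1+\frac1{a(a+2)}\big)$. We call such $\alpha$ \emph{typical}.

\subsection{Cocycles and the rotation number}
For a $1$-periodic ${\rm SL}(2,\C)$-valued function $A$ we write $A_t(z)=A(z+(t-1)\alpha)\cdots A(z)$ for $t\ge1$, $A_0=I$, and $A_{-t}(z)=A_t(z-t\alpha)^{-1}$. Its Lyapunov exponent on the line $\Im z=y$ is
$$
\inf_{t\ge1}\frac1t\int_\T\ln\|A_t(x+iy)\|\,dx .
$$
The letter $A$ will always stand for the cocycle of \eqref{amo},
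$$
A(z)=\begin{pmatrix}E-2\cos2\pi z&-1\\1&0\end{pmatrix}.
$$
We use the Thouless formula $L(E)=\int\ln|E-E'|\,d\nu(E')$, the continuity of $N$, and formula \eqref{jensen}; see \cite{bj,avila}.

Let $P_t(z)=P_t(E,z)$, $t\in\Z$, be the solution of
\begin{equation}\label{eq}
u_{t+1}+u_{t-1}+2\cos2\pi(z+t\alpha)u_t=Eu_t
\end{equation}
with $P_0=0$ and $P_1=1$. For $t\ne0$ it is a trigonometric polynomial in $z$ of degree $|t|-1$. For real $z$, all its zeros in $E$ are real. Up to signs and shifts of $z$, the entries of $A_t$ are $P_{t+1}$, $P_t$ and $P_{t-1}$. Let $\xi_t(z)$ be the first row of $A_t(z)$, and $e_2=(0,1)^T$. Then
\begin{equation}\label{rows}
\xi_te_2=-P_t,\qquad \xi_j(z+t\alpha)A_t(z)=\xi_{j+t}(z),\qquad
\det\begin{pmatrix}\xi_j(z)\\ \xi_{j'}(z)\end{pmatrix}=-P_{j'-j}(z+j\alpha).
\end{equation}

Let $E\in\Sigma_\alpha$. Since $L(E)=0$, the growth of $A_t$ on $\R$ is uniformly subexponential \cite{furman}. Since $A_t$ is a trigonometric polynomial of degree at most $|t|$, for every $\e>0$
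\begin{equation}\label{subexp}
\|A_t(z)\|\le C_\e e^{(2\pi|\Im z|+\e)|t|}.
\end{equation}

Let $R_s$ denote the rotation by the angle $2\pi s$. A map $B:\T\to{\rm SL}(2,\R)$ has degree $n$ if it is homotopic to $x\mapsto R_{nx}$. A real cocycle of degree zero has a fibered rotation number $\rho\in\T$. We recall that
\begin{equation}\label{rot}
N(E)=1-2\rho(A),\qquad \rho\big(B(\cdot+\alpha)^{-1}AB\big)=\rho(A)-\alpha\deg B \pmod 1 .
\end{equation}

\subsection{The chiral gauge}\label{chiral}
Put $\sigma(\theta)=2|\sin\pi\theta|$ and
$$
(\widetilde H_\theta u)_n=\sigma(\theta+n\alpha)u_{n+1}+\sigma(\theta+(n-1)\alpha)u_{n-1}.
$$
This family has density of states $\nu$, and hence spectrum $\Sigma_\alpha$ for every $\theta$ \cite{mz,jk}. Here is the reason. After changing the signs of basis vectors, $\widetilde H_\theta$ equals $U+U^*+V+V^*$, where
$$
(Uu)_n=-ie^{\pi i(\theta+n\alpha)}u_{n+1},\qquad (Vu)_n=ie^{-\pi i(\theta+n\alpha)}u_{n+1}.
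$$
These unitaries satisfy $VU=e^{2\pi i\alpha}UV$, and the mean of $\langle\delta_0,U^aV^b\delta_0\rangle$ over $\theta\in[0,2]$ is zero unless $a=b=0$. The operator \eqref{amo} has the same structure, so the two densities of states have the same moments.

Since $\sigma(0)=0$, the operator $\widetilde H_0$ has a half-line direct summand. Let $\mu$ be its spectral measure at the boundary site. It is a probability measure supported in $\Sigma_\alpha$, and its orthonormal polynomials are given by
\begin{equation}\label{op}
\sigma((n+1)\alpha)\psi_{n+1}+\sigma(n\alpha)\psi_{n-1}=E\psi_n,\qquad \psi_{-1}=0,\quad\psi_0=1 .
\end{equation}

\subsection{Three facts from harmonic analysis}
The first is the two-sided large sieve inequality of Montgomery and Vaughan \cite{mv}. If the points $\theta_n\in\T$ are $\delta$-separated and $\cT$ is a set of consecutive integers, then $\sum_{t\in\cT}|\sum_nb_ne^{2\pi it\theta_n}|^2$ differs from $\#\cT\sum|b_n|^2$ by at most $\delta^{-1}\sum|b_n|^2$. By \eqref{cf}, this gives
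\begin{equation}\label{sieve}
(\#\cT-2q_k)\sum_{n=0}^{q_k-1}|b_n|^2\le\sum_{t\in\cT}\Big|\sum_{n=0}^{q_k-1}b_ne^{2\pi int\alpha}\Big|^2\le(\#\cT+2q_k)\sum_{n=0}^{q_k-1}|b_n|^2 .
\end{equation}

The second is the weak type inequality \cite{loomis}. For a finite real measure $\eta$ with total variation $\|\eta\|$,
\begin{equation}\label{weak}
\Big|\Big\{E\in\R:\Big|{\rm p.v.}\!\int\frac{d\eta(E')}{E'-E}\Big|>t\Big\}\Big|\le\frac{C\|\eta\|}t .
\end{equation}

The third is the Wiener--Masani factorization \cite{wm}. Let $H$ be a positive definite matrix function on the unit circle, with $H$ and $H^{-1}$ bounded. Then $H=Y^*Y$ almost everywhere, where $Y$ and $Y^{-1}$ are bounded and holomorphic in the disc. The factor $Y$ is unique up to a constant unitary matrix on the left.

\section{Growth of the dual solution: Proof of Theorem \ref{lower}}\label{sec:lower}

\subsection{Aubry duality at infinity}
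Let $\omega=e^{2\pi i\alpha}$ and $\zeta=e^{2\pi iz}$. For $E\in\C$ define $g_n$ and $h_n$ by $g_{-1}=h_{-1}=0$, $g_0=h_0=1$ and
\begin{equation}\label{gh}
\begin{aligned}
(1-\omega^{n+1})g_{n+1}+(1-\omega^{-n})g_{n-1}&=Eg_n,\\
(1-\omega^{-n-1})h_{n+1}+(1-\omega^{n})h_{n-1}&=Eh_n .
\end{aligned}
\end{equation}
Since $|1-\omega^n|=\sigma(n\alpha)$, these recursions differ from \eqref{op} only by phases. Thus $|g_n|=|h_n|=|\psi_n(E)|$. Put
$$
\gamma_m(t)=\sum_{n=0}^mg_nh_{m-n}\omega^{nt}.
$$

\begin{Lemma}\label{dual}
Let $t\ge1$ and $0\le m\le2t-2$. The coefficient of $\zeta^{1-t+m}$ in $P_t$ has modulus $|\gamma_m(t)|$. If $E$ is real, then
\begin{equation}\label{symm}
|\gamma_m(t)|=|\gamma_{2t-2-m}(t)| .
\end{equation}
\end{Lemma}

\begin{proof}
We work with formal Laurent series in $\zeta$ that have finitely many negative powers. Let $g(\zeta)=\sum g_n\zeta^n$ and $h(\zeta)=\sum h_n\zeta^n$, and set
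$$
u_t=(-\zeta)^{-t}\omega^{-t(t-1)/2}g(\zeta\omega^t),\qquad v_t=(-\zeta)^{t}\omega^{t(t+1)/2}h(\zeta\omega^t).
$$
For $u$, equation \eqref{eq} at $t=0$ reads
$$
-\zeta^{-1}g(\zeta\omega)-\zeta\omega^{-1}g(\zeta\omega^{-1})+(\zeta+\zeta^{-1})g(\zeta)=Eg(\zeta).
$$
This is the first line of \eqref{gh}. In the same way, the equation for $v$ at $t=0$ is the second line. Replacing $\zeta$ by $\zeta\omega^t$ gives \eqref{eq} for every $t$.

The Wronskian $W=u_1v_0-u_0v_1$ equals $u_2v_1-u_1v_2$, that is, $W(\zeta)=\omega W(\zeta\omega)$. As $\alpha$ is irrational, $W$ is a multiple of $\zeta^{-1}$. Its lowest coefficient shows that $W=-\zeta^{-1}$. Therefore $P_t=(u_tv_0-u_0v_t)/W$ is given by
$$
(-1)^{t-1}P_t=\omega^{-t(t-1)/2}\zeta^{1-t}g(\zeta\omega^t)h(\zeta)-\omega^{t(t+1)/2}\zeta^{1+t}g(\zeta)h(\zeta\omega^t).
$$
The second term contains only powers $\zeta^j$ with $j>t$, which proves the first claim. If $E$ is real, then $P_t$ is real on $|\zeta|=1$. So the coefficients of $\zeta^j$ and $\zeta^{-j}$ have the same modulus, and this is \eqref{symm}.
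\end{proof}

\subsection{A doubling inequality}
For real $E$ and $r>0$ let $\Phi(r)=\sum_{0\le n<r}\psi_n(E)^2$.

\begin{Proposition}\label{doubling}
For every irrational $\alpha$, every $E\in\R$ and every $k\ge12$, we have $\Phi(q_k)\ge1.038\,\Phi(q_{k-11})$. Consequently $\Phi(q_k)\ge\frac12e^{k/300}$ for all $k$.
\end{Proposition}

\begin{proof}
Let $q=q_k$ and $q'=q_{k-9}$, so that $q\ge55q'\ge165$. Let $\cT=\Z\cap[q/4,q/2]$. Then $\#\cT-2q'\ge q/5$ and $\#\cT+2q\le5q/2$. We estimate
$$
S=\sum_{t\in\cT}\sum_{0\le m<q'}|\gamma_m(t)|^2
$$
from both sides. The left inequality in \eqref{sieve}, applied with $q'$ for each $m$, gives
$$
S\ge\frac q5\sum_{n+n'<q'}\psi_n^2\psi_{n'}^2\ge\frac q5\,\Phi(q'/2)^2 .
$$
If $t\in\cT$ and $0\le m<q'$, then $m'=2t-2-m$ lies in $[2q/5,q)$. By \eqref{symm} and the right inequality in \eqref{sieve},
$$
S\le\sum_{2q/5\le m'<q}\ \sum_{t\in\cT}|\gamma_{m'}(t)|^2\le\frac{5q}2\sum_{2q/5\le n+n'<q}\psi_n^2\psi_{n'}^2\le5q\,\Phi(q)\big(\Phi(q)-\Phi(q/5)\big).
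$$
In the last step we used that one of $n,n'$ is at least $q/5$.

Hence the ratio $X=\Phi(q)/\Phi(q'/2)$ satisfies $X(X-1)\ge\frac1{25}$, which forces $X\ge1.038$. Since $q'/2\ge q_{k-11}$, the first claim follows. The second follows from $\Phi(q_j)\ge1$ and $\ln1.038>11/300$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
The $\psi_n$ are orthonormal in $L^2(\mu)$, so $\sum(n+1)^{-1.1}\psi_n(E)^2<\infty$ for $\mu$-almost every $E$. Fix such an $E$; constants may now depend on it. Then $\Phi(t)\le Ct^{1.1}$ for $t\ge1$. By Lemma \ref{dual} and the Cauchy--Schwarz inequality, every coefficient of $P_t$ has modulus at most $\Phi(t)$. Therefore
$$
\sup_{x\in\R}\|A_t(x)\|\le Ct^{2.1},\qquad t\ge1 .
$$

Let $q=q_k$ be large. Put $M=C(6q)^{2.1}$ and $r_0=1/(6qM)$. For complex $E'$ with $|E'-E|\le r_0$ and for $t\le6q$, expanding the product in powers of $E'-E$ shows that the transfer matrices at energy $E'$ have norm at most $M(1+Mr_0)^t\le eM$.

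Consider the vector $\Psi(E')=(\psi_n(E'))_{n<q}\in\C^q$. By Lemma \ref{dual} and \eqref{sieve},
$$
3q\,\|\Psi(E')\|^2\le\sum_{m<q}\ \sum_{q\le t<6q}|\gamma_m(t)|^2\le\sum_{q\le t<6q}\int_\T|P_t(E',x)|^2dx\le5q(eM)^2,
$$
where $\gamma_m(t)$ is taken at the energy $E'$. So $\|\Psi\|\le4M$ on the disc $|E'-E|\le r_0$. Since $M/r_0\le Cq^{5.2}$, Cauchy's estimate gives
$$
\|\Psi(E')-\Psi(E)\|\le\tfrac12\qquad\text{for }|E'-E|\le q^{-6}.
$$

The polynomial $E'\mapsto\sum_{n<q}\psi_n(E)\psi_n(E')$ is therefore at least $\Phi(q)/2$ on $[E-q^{-6},E+q^{-6}]$. Its square has $\mu$-integral $\Phi(q)$. By Proposition \ref{doubling},
$$
\mu\big([E-q_k^{-6},E+q_k^{-6}]\big)\le\frac4{\Phi(q_k)}\le8e^{-k/300}.
$$
For $q_{k+1}^{-6}\le r\le q_k^{-6}$ this yields
$$
\frac{\ln\mu([E-r,E+r])}{\ln r}\ge\frac{k/300-\ln8}{6\ln q_{k+1}} .
$$
So the lower local dimension of $\mu$ is at least $1/(1800\,\ell(\alpha))$ almost everywhere. As $\mu$ is supported in $\Sigma_\alpha$, the mass distribution principle finishes the proof.\qed

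\section{Weak links: Proof of Theorem \ref{sum}}\label{sec:sum}

Let $I=(-\e,\e)\subset\T$. In $\widetilde H_\theta$, delete the link between $n$ and $n+1$ whenever $\theta+n\alpha\in I$. What remains is a direct sum of finite blocks. For $\theta\in I$ let $R(\theta)$ be the first return time to $I$. The block that follows a deleted link of phase $\theta$ is the Jacobi matrix $J_\theta$ of size $R(\theta)$ with zero diagonal and off-diagonal entries $\sigma(\theta+j\alpha)$, $1\le j<R(\theta)$.

The decoupled operator has integrated density of states
$$
N^0(E)=\int_I\#\{\text{eigenvalues of }J_\theta\text{ not exceeding }E\}\,d\theta .
$$
Its logarithmic potential is $L^0(E)=\int_I\ln|\det(E-J_\theta)|\,d\theta$.

\smallskip
\noindent\textbf{Step 1: comparison of $L$ and $L^0$.}
The $L^1$ distance between the eigenvalue counting functions of two Hermitian matrices is at most the trace norm of their difference. We apply this to long boxes and pass to the limit, obtaining
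$$
\int_\R|N-N^0|\,dE\le2\int_I\sigma(\theta)\,d\theta\le4\pi\e^2 .
$$
By the Thouless formula and integration by parts, $L-L^0$ is almost everywhere a constant multiple of the Hilbert transform of $N-N^0$. So \eqref{weak} gives
\begin{equation}\label{step1}
\big|\{|L-L^0|\ge\e/2\}\big|\le C\e .
\end{equation}

\noindent\textbf{Step 2: a lower bound for $L^0$.}
Let $m_\theta(E)$ be the upper right entry of $(J_\theta-E)^{-1}$. By Cramer's rule,
$$
|m_\theta(E)|=|\det(E-J_\theta)|^{-1}\prod_{j=1}^{R(\theta)-1}\sigma(\theta+j\alpha).
$$
The first return tower over $I$ fills $\T$. Hence
$$
\int_I\sum_{j=0}^{R(\theta)-1}\ln\sigma(\theta+j\alpha)\,d\theta=\int_\T\ln\sigma=0 .
$$
Since $\sigma\le2\pi\e$ on $I$, it follows that
$$
L^0(E)=-\int_I\ln\big(\sigma(\theta)|m_\theta(E)|\big)\,d\theta\ge2\e-D(E),\qquad D(E)=\int_I\ln^+\big(2\pi e\,\e|m_\theta(E)|\big)\,d\theta .
$$

By the spectral theorem, $m_\theta$ is the Cauchy transform of a real measure of total variation at most one. Integrating \eqref{weak} against $dt/t$ gives $\int_\R\ln^+(2\pi e\,\e|m_\theta|)\,dE\le C\e$. Thus $\int_\R D\,dE\le C\e^2$, and $|\{D\ge\e/2\}|\le C\e$.

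If $L(E)\le\e$, then $D(E)+|L(E)-L^0(E)|\ge\e$. Together with \eqref{step1}, this proves the theorem.\qed

\section{Holomorphic frames at a finite scale}\label{sec:frame}

In this section $\alpha$ is irrational and $E\in\Sigma_\alpha$.

\subsection{A monotone function of the scale}
For $\lambda>2\pi|\Im z|$ define the positive definite matrix
$$
Q_\lambda(z)=\sum_{t\in\Z}e^{-2\lambda|t|}\xi_t(z)^*\xi_t(z).
$$
The series converges by \eqref{subexp}. It is a Lyapunov metric, and a two-sided weighted form of the matrix used in power-law subordinacy theory \cite{jl}. By \eqref{rows},
\begin{equation}\label{Qinv}
e^{-2\lambda|t|}Q_\lambda(z)\le A_t(z)^*Q_\lambda(z+t\alpha)A_t(z)\le e^{2\lambda|t|}Q_\lambda(z).
\end{equation}
Using \eqref{rows} and the Cauchy--Binet formula, we introduce
\begin{equation}\label{vw}
\begin{aligned}
v_\lambda(z)&=\ln\langle Q_\lambda(z)e_2,e_2\rangle=\ln\sum_te^{-2\lambda|t|}|P_t(z)|^2,\\
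w_\lambda(z)&=\ln\det Q_\lambda(z)=\ln\sum_{j<j'}e^{-2\lambda(|j|+|j'|)}|P_{j'-j}(z+j\alpha)|^2 .
\end{aligned}
\end{equation}
Let $\bar v_\lambda(y)$ and $\bar w_\lambda(y)$ be the means of these functions over the line $\Im z=y$. They are even in $y$ and nonincreasing in $\lambda$. Put
$$
\cF(\lambda)=\bar v_\lambda(0)+\bar w_\lambda(0).
$$

\begin{Lemma}\label{trade}
If $0<2\pi y<\lambda$, then $\bar v_\lambda(y)\le\bar v_{\lambda-2\pi y}(0)$ and $\bar w_\lambda(y)\le\bar w_{\lambda-2\pi y}(0)$.
\end{Lemma}

\begin{proof}
Each $\zeta^{|t|}P_t$ is a polynomial in $\zeta=e^{2\pi iz}$. Hence
$$
\ln\sum_te^{-2(\lambda-2\pi y)|t|}\big|\zeta^{|t|}P_t\big|^2
$$
is subharmonic in the unit disc and continuous up to the circle. Its circular means increase with the radius. They equal $\bar v_\lambda(y)$ at radius $e^{-2\pi y}$ and $\bar v_{\lambda-2\pi y}(0)$ at radius $1$. For $w$, use the factor $\zeta^{|j|+|j'|}$.
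\end{proof}

For $0<\kappa\le\frac12$, the increment of $\cF$ at the $k$-th scale is
\begin{equation}\label{gain}
G_k=\cF(\kappa/q_{k+1})-\cF(7/q_k)\ge0 .
\end{equation}

\subsection{Construction of the frame}

\begin{Lemma}\label{factor}
Let $H$ be a continuous $1$-periodic function on the two lines $\Im z=\pm y_0$. Suppose that its values are positive definite $2\times2$ matrices of determinant one, and that $H(\bar z)=\overline{H(z)}$. Then there is a bounded holomorphic map $B_0:\{|\Im z|<y_0\}\to{\rm SL}(2,\C)$, real on $\R$, such that $B_0^*HB_0=I$ almost everywhere on the boundary and $B_0(z+1)=B_0(z)R_{-\beta}$ for some $\beta\in[0,1)$.
\end{Lemma}

\begin{proof}
Map the strip conformally onto the disc and factorize $H=Y^*Y$. The function $\det Y$ and its reciprocal are bounded and have modulus one on the boundary, so $\det Y$ is constant.

The map $\overline{Y(\bar z)}$ is another factor of $H$. So it equals $WY(z)$ with $W$ unitary, and $\overline WW=I$. Thus $W$ is symmetric, and $W=S^TS$ for some unitary $S$. Replacing $Y$ by $SY$ makes it real on $\R$. Changing the sign of a row, if necessary, gives $\det Y=1$.

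Finally, $Y(z+1)$ is also a factor. So $Y(z+1)=UY(z)$ with $U$ unitary, real and of determinant one, that is, $U=R_\beta$. Take $B_0=Y^{-1}$.
\end{proof}

\begin{Proposition}\label{frame}
Let $0<\kappa\le\frac12$ and $q=q_k\ge20$. There is a $1$-periodic holomorphic map $B:\{|\Im z|<1/q\}\to{\rm SL}(2,\C)$, real on $\R$, such that $\tA(z)=B(z+\alpha)^{-1}A(z)B(z)$ has the following properties.
\begin{enumerate}
\item $\|\tA_t(z)\|\le2e^{(2\pi+\kappa)|t|/q}$ for all $t\in\Z$ and $|\Im z|<1/q$.
\item $\int_\T\ln\|\tA_t(x)\|\,dx\le G_k+3$ for $|t|\le q_{k+1}$.
\item $|\deg B|\le q(G_k+3)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $y_0=1/q$ and $\lambda=(2\pi+\kappa)/q$. Write $Q=Q_\lambda$, $H=Q/\sqrt{\det Q}$, $\bar v=\bar v_\lambda$ and $\bar w=\bar w_\lambda$. We have $\lambda\le7/q$ and $\lambda-2\pi y_0\ge\kappa/q_{k+1}$. So Lemma \ref{trade} gives
\begin{equation}\label{incr}
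\bar v(y_0)-\bar v(0)\le G_k,\qquad\bar w(y_0)-\bar w(0)\le G_k .
\end{equation}
Apply Lemma \ref{factor} to the restriction of $H$ to $\Im z=\pm y_0$, and set $B(z)=B_0(z)R_{\beta z}$. This map is periodic. The factor $R_{\beta z}$ is orthogonal on $\R$ and has norm at most $e^{2\pi/q}\le\sqrt2$ on the strip. In estimates of norms on $\R$ we may therefore use $B_0$ in place of $B$.

\smallskip
\noindent\textbf{Proof of (1).} On the boundary, \eqref{Qinv} shows that $B_0(z+\alpha)^{-1}A(z)B_0(z)$ has condition number at most $e^{2\lambda}$. Its determinant is one, so its norm is at most $e^\lambda$. By the maximum principle the same bound holds in the strip, and (1) follows.

\smallskip
\noindent\textbf{The frame on the real axis.} The function
$$
\ln\tr(B_0^*QB_0)=\ln\sum_te^{-2\lambda|t|}\|\xi_tB_0\|^2
$$
is bounded, periodic and subharmonic. On the boundary it equals $\ln2+\frac12w_\lambda$. So its mean over $\R$ is at most $\ln2+\frac12\bar w(y_0)$. For real $x$ let
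$$
S(x)=B_0(x)^TH(x)B_0(x),\qquad\Delta(x)=\ln\tr S(x).
$$
Then $\det S=1$, so $\|S^{\pm1}\|\le e^\Delta$. By the above and \eqref{incr},
\begin{equation}\label{Delta}
\int_\T\Delta\le\ln2+\tfrac12\big(\bar w(y_0)-\bar w(0)\big)\le\ln2+\tfrac12G_k .
\end{equation}

\noindent\textbf{Proof of (2).} Let $\lambda'=\kappa/q_{k+1}$ and $|t|\le q_{k+1}$. For real $x$ put
$$
X=Q(x),\qquad Y=A_t(x)^TQ(x+t\alpha)A_t(x).
$$
Monotonicity in $\lambda$ and \eqref{Qinv} give $X\le Q_{\lambda'}(x)$ and $Y\le e\,Q_{\lambda'}(x)$. For positive $2\times2$ matrices we have $\det(X+Y)\ge\det X\cdot\tr(X^{-1}Y)$. Consequently
$$
16\det Q_{\lambda'}(x)\ge\sqrt{\det Q(x)\det Q(x+t\alpha)}\ \tr\big(S(x)^{-1}Z^TS(x+t\alpha)Z\big),
$$
where $Z=B_0(x+t\alpha)^{-1}A_t(x)B_0(x)$. The trace is at least $e^{-\Delta(x)-\Delta(x+t\alpha)}\|\tA_t(x)\|^2$. Take logarithms, integrate, and use \eqref{Delta}:
$$
2\int_\T\ln\|\tA_t\|\le\ln16+\bar w_{\lambda'}(0)-\bar w(0)+2\int_\T\Delta\le\ln64+2G_k .
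$$

\noindent\textbf{Proof of (3).} Let $b$ be the first row of $B_0$. Since $\det B_0=1$, we have $\|b\|=\|B_0^{-1}e_2\|$. On the boundary, therefore, $\|b\|^2=\langle He_2,e_2\rangle$, and the mean of $\ln\|b\|^2$ is $\bar v(y_0)-\frac12\bar w(y_0)$.

On $\R$ we have $\langle He_2,e_2\rangle\le e^\Delta\|b\|^2$. By the first inequality in \eqref{Delta}, the mean of $\ln\|b\|^2$ over $\R$ is at least $\bar v(0)-\frac12\bar w(y_0)-\ln2$. So, by \eqref{incr}, the boundary mean exceeds the real mean by at most $G_k+\ln2$.

For a real unit vector $e$, consider the periodic holomorphic function $f_e(z)=b(z)R_{\beta z}e$. The first row of $B$ winds $|\deg B|$ times around the origin, so $f_e$ has at least $2|\deg B|$ zeros in $\T$. Let $m_e(y)$ be the mean of $\ln|f_e|$ over $\Im z=y$. By Jensen's formula, $m_e$ is convex and its slope jumps by at least $4\pi|\deg B|$ at $y=0$. Hence
$$
4\pi y_0|\deg B|\le m_e(y_0)+m_e(-y_0)-2m_e(0).
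$$
On the boundary $|f_e|\le\sqrt2\,\|b\|$. On $\R$, the average of $\ln|f_e|$ over all unit vectors $e$ is $\ln\|b\|-\ln2$. Averaging the last inequality over $e$ gives $4\pi y_0|\deg B|\le G_k+4\ln2$, which implies (3).
\end{proof}

\section{The arithmetic obstruction: Proof of Theorem \ref{arith}}\label{sec:arith}

\subsection{Growth away from the band center}
The following lemma is proved in Section \ref{sec:adiabatic}.

\begin{Lemma}\label{adiabatic}
Consider a sequence of data $(\alpha,k,\kappa,\tA)$, and write $q=q_k$ and $a=a_{k+1}$. Each $\tA$ is a $1$-periodic holomorphic ${\rm SL}(2,\C)$ cocycle on $|\Im z|<1/q$, real and of degree zero on $\T$. Suppose that $\kappa\to0$ and $a\to\infty$ along the sequence, and that
\begin{enumerate}
\item $\|\tA_t(z)\|\le2e^{(2\pi+\kappa)|t|/q}$ for all $t$ and $|\Im z|<1/q$;
\item $\max_{|t|\le q_{k+1}}\int_\T\ln\|\tA_t(x)\|\,dx=o(a)$;
\item the Lyapunov exponent of $\tA$ on $\Im z=y$ is at least $2\pi|y|$ for $|y|<1/q$.
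\end{enumerate}
Then $\|2q\rho(\tA)\|\to\frac12$.
\end{Lemma}

\begin{Proposition}\label{growth}
There is an absolute constant $\kappa\in(0,\frac1{20}]$ with the following property. If $\alpha$ is irrational, $E\in\Sigma_\alpha$, $q_k\ge1/\kappa$ and $\|q_kN(E)\|\le\frac14$, then the increment \eqref{gain} satisfies
$$
G_k\ge\kappa a_{k+1}-1 .
$$
\end{Proposition}

\begin{proof}
Otherwise there are counterexamples $(\alpha,k,E)$ for a sequence $\kappa\to0$. Since $0\le G_k<\kappa a_{k+1}-1$, we have $a=a_{k+1}\to\infty$ and $G_k=o(a)$.

Let $B$ and $\tA$ be given by Proposition \ref{frame}. Conjugation preserves Lyapunov exponents, so by \eqref{jensen} Lemma \ref{adiabatic} applies. Thus $\|2q\rho(\tA)\|\to\frac12$. On the other hand, \eqref{rot} gives
$$
2q\rho(\tA)=-qN(E)-2(q\alpha-p_k)\deg B\pmod1 .
$$
By \eqref{cf} and Proposition \ref{frame}(3), the last term has modulus at most $2(G_k+3)/a$, which tends to zero. Hence $\|qN(E)\|\to\frac12$, a contradiction.
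\end{proof}

\subsection{H\"older points}
Let $0<s<1$. Suppose that $E\in\Sigma_\alpha$ and that $\nu([E-r,E+r])\le Mr^s$ for all $r>0$. For complex $E'$ with $|E'-E|\le\eta$, the Thouless formula and $L(E)=0$ give
\begin{equation}\label{holder}
L(E')\le\int\ln\Big(1+\frac\eta{|E-E''|}\Big)\,d\nu(E'')\le C(s)M\eta^s .
\end{equation}
If $d(E)>s$, the hypothesis holds for some $M$.

\begin{Lemma}\label{poly}
If $E\in\Sigma_\alpha$ and $d(E)>s$, then $\cF(\lambda)\le(7+16/s)\ln(1/\lambda)+C(\alpha,E,s)$ for $0<\lambda\le1$.
\end{Lemma}

\begin{proof}
Let $0<\eta\le1$. Let $u$ be the solution of \eqref{eq} at energy $E+i\eta$ and real phase $x$ that is square summable at $-\infty$. Put $m(x)=u_1/u_0$. Then $\Im m>0$, $\int_\T\ln|m|=L(E+i\eta)$, and
$$
m(x)=E+i\eta-2\cos2\pi x-\frac1{m(x-\alpha)} .
$$
It follows that $\eta\le\Im m\le C/\eta$. Taking imaginary parts, we also get
$$
2\ln|m(x-\alpha)|=\ln\Im m(x-\alpha)-\ln\Im m(x)+\varphi_\eta(x),\qquad\varphi_\eta=\ln\frac{\Im m}{\Im m-\eta}\ge0 .
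$$
In particular $\int_\T\varphi_\eta=2L(E+i\eta)$. For $-T\le j\le j'\le T$, summing the last identity along the orbit gives
$$
C^{-1}\eta\le|u_{j'}/u_j|\le C\eta^{-1}e^{h},\qquad h(x)=\frac12\sum_{|l|\le T}\varphi_\eta(x+l\alpha).
$$
By variation of constants, $P_{j'-j}(E+i\eta,x+j\alpha)=\sum_{l=j}^{j'-1}u_ju_{j'}/(u_lu_{l+1})$. The zeros of $P_{j'-j}$ in the energy are real, so moving the energy to $E$ does not increase the modulus. Hence
$$
|P_{j'-j}(E,x+j\alpha)|\le CT\eta^{-2}e^{h(x)} .
$$

Apply this with $T=2^n$ and $\eta=T^{-2/s}$, and call the resulting function $h_n$. By \eqref{holder}, $\int_\T h_n\le C2^{-n}$. So $h_*=\sum_{n\ge0}h_n$ is integrable, and for all $j\ne j'$
$$
|P_{j'-j}(E,x+j\alpha)|\le Ce^{h_*(x)}(|j|+|j'|)^{\gamma},\qquad\gamma=1+4/s .
$$
Substituting in \eqref{vw} gives $v_\lambda+w_\lambda\le4h_*+(4\gamma+3)\ln(1/\lambda)+C$. Integration proves the lemma.
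\end{proof}

\subsection{Proof of Theorem \ref{arith}}
Let $\kappa$ be as in Proposition \ref{growth}. Choose an absolute constant $K$ such that $q_{k+K}\ge7q_{k+1}/\kappa$ for all $\alpha$ and $k$. Since $\cF$ is nonincreasing,
$$
G_k\le\cF(7/q_{k+K})-\cF(7/q_k).
$$
The sum over $k$ telescopes. By Lemma \ref{poly}, for large $n$,
$$
\sum_{k<n}G_k\le K\big(\cF(7/q_{n+K})-\cF(7)\big)\le K(7+16/s)\ln q_{n+K}+C(\alpha,E,s).
$$
All $G_k$ are nonnegative. By Proposition \ref{growth}, the sum in Theorem \ref{arith} is therefore at most $\kappa^{-1}\big(n+\sum_{k<n}G_k\big)+C(\alpha)$. Since $q_{n+K}\ge2^{(n-1)/2}$, the theorem follows.\qed

\section{Proofs of the remaining results}\label{remain}

We first show that the condition in Theorem \ref{arith} is very restrictive.

\begin{Lemma}\label{thin}
For every $B>0$ there is $c(B)\in(0,\frac12]$ with the following property. If $\alpha$ is typical, then for every $n_0$ the set
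$$
\mathcal R(B,n_0)=\Big\{r\in[0,1]:\sum_{k<n:\ \|q_kr\|\le1/4}a_{k+1}\le Bn\ \text{ for all }n\ge n_0\Big\}
$$
has upper box dimension at most $1-c(B)$.
\end{Lemma}

\begin{proof}
The series $\sum a\log_2\big(1+\frac1{a(a+2)}\big)$ diverges. Choose $M=M(B)$ so that its sum over $1000\le a\le M$ exceeds $12B$. Let $k_1<k_2<\cdots$ be the indices with $1000\le a_{k+1}\le M$, and write $b_i=a_{k_i+1}$. For large $n$ we have $\sum_{k_i<n}b_i\ge12Bn$.

Partition $[0,1)$ into dyadic intervals of length $l_i\in\big(\frac1{64q_{k_i}},\frac1{32q_{k_i}}\big]$. Let $X_i$ be the indicator function of the union of those intervals that lie in $\{r:\|q_{k_i}r\|\le\frac14\}$.

For $i\ge2$ we have $q_{k_i}\ge1000q_{k_{i-1}}$, so $l_{i-1}>15/q_{k_i}$. Each interval of the previous partition thus contains at least $\frac{13}{15}l_{i-1}q_{k_i}$ complete components of $\{\|q_{k_i}r\|\le\frac14\}$. Each such component contains a set of measure at least $\frac7{16q_{k_i}}$ on which $X_i=1$. So $X_i=1$ on at least a third of each interval of the previous partition. The mean of $e^{-b_iX_i/M}$ over such an interval is at most
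$$
1-\tfrac13(1-e^{-b_i/M})\le e^{-b_i/(6M)} .
$$
The functions $X_1,\dots,X_{i-1}$ are constant on these intervals. Iterating and using Chebyshev's inequality, we get for large $n$
$$
\Big|\Big\{r:\sum_{k_i<n}b_iX_i(r)\le Bn\Big\}\Big|\le e\cdot\exp\Big(\frac{Bn}M-\frac1{6M}\sum_{k_i<n}b_i\Big)\le e^{1-Bn/M}.
$$

The set on the left contains $\mathcal R(B,n_0)\cap[0,1)$. It is a union of intervals of length at least $1/(64q_n)$. So it can be covered by $Cq_ne^{-Bn/M}$ intervals of length $1/q_n$. Since $\frac1n\ln q_n\to\ell_0$, the lemma holds with $c(B)=\min\{\frac12,B/(M\ell_0)\}$.
\end{proof}

By Theorem \ref{arith}, for typical $\alpha$ and $s\in(0,1)$,
\begin{equation}\label{incl}
N\big(\{E\in\Sigma_\alpha:d(E)>s\}\big)\subset\bigcup_{n_0}\mathcal R(2\ell_0C_s,n_0).
\end{equation}

\begin{Lemma}\label{cover}
Let $\alpha$ be irrational and $s>0$.
\begin{enumerate}
\item If $X\subset\{E\in\Sigma_\alpha:d(E)<s\}$ and $N(X)$ has upper box dimension at most $b$, then $\dimH X\le sb$.
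\item If $s<1$, then $\dimH\{E\in\Sigma_\alpha:d(E)>s\}\le1-s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Every $E\in X$ is the center of arbitrarily short intervals of radius $r$ and $\nu$-measure at least $r^s$. Fix $j_0$. By the Vitali lemma there is a disjoint family of such intervals, with radii $r_i<2^{-j_0}$, whose fivefold dilates cover $X$.

Consider those with $2^{-j-1}\le r_i<2^{-j}$. Their images under $N$ are intervals of length at least $2^{-(j+1)s}$. These have disjoint interiors and meet $N(X)$. So there are at most $C_\e2^{js(b+\e)}$ of them, for every $\e>0$. If $D>sb$, it follows that $\sum r_i^D\to0$ as $j_0\to\infty$.

(2) The set is contained in the union, over integers $M$, of the sets $X_M$ of $E\in\Sigma_\alpha$ such that $\nu([E-r,E+r])\le Mr^s$ for all $r>0$. By \eqref{holder}, the $\eta$-neighborhood of $X_M$ in $\R$ lies in $\{L\le C(s)M\eta^s\}$. By Theorem \ref{sum}, it has measure $O(\eta^s)$ as $\eta\to0$. So $X_M$ has upper box dimension at most $1-s$.
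\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}:}
Let $\alpha$ be typical. Theorem \ref{lower} gives $\dimH\Sigma_\alpha\ge1/(1800\,\ell_0)$.

For the upper bound let $c_0=c(2\ell_0C_{1/4})$, an absolute constant, and put $s=1/(2-c_0)$. We split $\Sigma_\alpha$ into three parts.
\begin{enumerate}
\item The set $\{d\le\frac14\}$ has dimension at most $\frac14$, by Lemma \ref{cover}(1) with $b=1$.
\item The set $\{d\ge s\}$ has dimension at most $1-s$, by Lemma \ref{cover}(2) applied with exponents increasing to $s$.
\item By \eqref{incl} and Lemma \ref{thin}, the set $\{\frac14<d<s\}$ is a countable union of sets whose images under $N$ have upper box dimension at most $1-c_0$. By Lemma \ref{cover}(1), it has dimension at most $s(1-c_0)=1-s$.
\end{enumerate}
Hence
$$
\dimH\Sigma_\alpha\le\max\Big\{\frac14,\frac{1-c_0}{2-c_0}\Big\}<\frac12 .
$$
The bound is independent of $\alpha$.\qed

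\medskip
\noindent\textbf{Proof of Corollary \ref{dos}:}
Let $\alpha$ be typical. The map $N$ sends $\nu$ to Lebesgue measure on $[0,1]$. By \eqref{incl} and Lemma \ref{thin}, $\nu(\{d>s\})=0$ for every $s\in(0,1)$. So $\nu$ is carried by $Z=\{d=0\}$, which has dimension zero by Lemma \ref{cover}(1). Every open interval that meets $\Sigma_\alpha$ has positive $\nu$-measure and so meets $Z$. Thus $N$ is not H\"older on it.

For each $n$, the measure $\nu$ is the average over $x$ of the spectral measures of $H_{\alpha,x}$ at $\delta_n$. So for almost every $x$ all these measures are carried by $Z$.\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{multi}:}
Apply Lemma \ref{cover}(1) with $b=1$ and exponents decreasing to $s$, and Lemma \ref{cover}(2) with exponents increasing to $s$. For the last claim take $s=\frac12$.\qed

\section{Proof of Lemma \ref{adiabatic}}\label{sec:adiabatic}

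It suffices to prove the conclusion along a subsequence of any given subsequence. All $o(1)$ terms refer to the limit along the sequence. Let $M(z)=\tA_q(z)$ and $\delta=q\alpha-p_k$. Then $q|\delta|<1/a\to0$.

\smallskip
\noindent\textbf{Step 1: the limiting trace.}
This step is modeled on the use of rational approximations in \cite{avila}. Fix $v_0<1$ and an integer $m\ge1$. By hypothesis (1) and Cauchy's estimate, the maps $w\mapsto\tA_t(w/q)$ with $|t|\le mq$ are uniformly bounded and uniformly Lipschitz on $|\Im w|\le v_0$. So a real shift of $z$ by $O(|\delta|)$ changes them by $o(1)$. In particular,
\begin{equation}\label{power}
\tA_{mq}(z)=M(z+(m-1)\delta)\cdots M(z)=M(z)^m+o(1)
\end{equation}
uniformly on $|\Im z|\le v_0/q$. For $0\le j<q$ we have
\begin{equation}\label{conj}
M(z+j\alpha)=\tA_j(z+\delta)M(z)\tA_j(z)^{-1},\qquad|j\alpha-jp_k/q|\le|\delta| .
\end{equation}
Since $p_k$ and $q$ are coprime, it follows that $\tr M(z+l/q)=\tr M(z)+o(1)$ uniformly in $l\in\Z$.

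After passing to a subsequence, $\tr M(w/q)$ therefore converges to a $1$-periodic holomorphic function $\tau(w)$ on $|\Im w|<1$. The convergence is uniform on each strip $|\Im w|\le v_0$. Let $r(w)\ge1$ be the larger modulus of the two roots of $\lambda+\lambda^{-1}=\tau(w)$. The function $\ln r$ is continuous and subharmonic.

A matrix $Z\in{\rm SL}(2,\C)$ with spectral radius $r_Z$ satisfies $r_Z^m\le\|Z^m\|\le2m\|Z\|r_Z^m$. We combine this with \eqref{power} and hypotheses (1) and (3). Passing to the limit along the sequence and then letting $m\to\infty$, we obtain
\begin{equation}\label{rbounds}
\ln r\le2\pi,\qquad\int_0^1\ln r(u+iv)\,du\ge2\pi|v|\quad\text{for }|v|<1 .
\end{equation}

\noindent\textbf{Step 2: $|\tau|\le2$ on $\R$.}
Suppose that $|\tau(u_0)|>2$ for some real $u_0$. Then there is $c\in(0,\frac14)$ such that, far enough along the sequence, $|\tr M(x)|\ge2+c$ whenever $\|qx-u_0\|\le2c$.

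Let $\|qx-u_0\|\le c$ and $m=\lfloor ca\rfloor$. The matrices $M(x+l\delta)$, $0\le l<m$, are uniformly bounded and have traces of modulus at least $2+c$. Consecutive ones differ by $o(1)$. So they are diagonalized by matrices $Z_l$ with $\|Z_l^{\pm1}\|\le C$ and $Z_{l+1}^{-1}Z_l=I+o(1)$, the expanding direction being the first coordinate. A cone around that coordinate is preserved and uniformly expanded. Hence $\|\tA_{mq}(x)\|\ge C^{-1}e^{c'm}$, with $c'>0$ fixed.

These $x$ form a set of measure $2c$, we have $\ln\|\tA_{mq}\|\ge0$ everywhere, and $mq\le q_{k+1}$. This contradicts hypothesis (2).

\smallskip
\noindent\textbf{Step 3: the trace is a cosine.}
By Step 2, $\ln r=0$ on $\R$. The first inequality in \eqref{rbounds} and the maximum principle give $\ln r(u+iv)\le2\pi v$ for $0<v<1$. By the second inequality in \eqref{rbounds}, equality holds. So the larger root $\lambda(w)$ is holomorphic on $0<\Im w<1$, and $\lambda(w)e^{2\pi iw}$ has modulus one. It is therefore constant, and
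\begin{equation}\label{cosine}
\tau(w)=2\cos2\pi(w-u_1)\quad\text{for some }u_1\in\R .
\end{equation}

\noindent\textbf{Step 4: the rotation number.}
The universal cover of ${\rm SL}(2,\R)$ acts on the line that covers the circle $\R/\Z$ of directions of nonzero vectors. Let $T(Z)$ be the translation number of an element $Z$. We use the following standard facts.
\begin{itemize}
\item $T$ is invariant under conjugation, $T(Z^m)=mT(Z)$, and $|T(ZZ')-T(Z)-T(Z')|\le1$.
\item $T$ is continuous, and multiplication by a central element adds a constant to it. So it is uniformly continuous on the preimage of any bounded subset of ${\rm SL}(2,\R)$.
\item $2\cos2\pi T(Z)$ is the point of $[-2,2]$ nearest to $\tr Z$.
\end{itemize}

Since $\tA$ has degree zero, it has a continuous periodic lift $\widehat A$ to the universal cover. Its rotation number $\rho=\lim\frac1t\int_\T T(\widehat A_t)$ represents $\rho(\tA)$, and $|t\rho-\int_\T T(\widehat A_t)|\le1$ for all $t\ge1$.

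Put $\vartheta(u)=T(\widehat A_q(u/q))$. The approximations in Step 1 come from moving along short real segments, so they hold for the lifts as well. Thus the functions $\vartheta$ are equicontinuous. By \eqref{conj}, $\vartheta(u+l)=\vartheta(u)+o(1)$ uniformly in $u\in\R$ and $l\in\Z$. By \eqref{power} with $m$ arbitrarily large,
$$
q\rho=\int_0^1\vartheta(u)\,du+o(1).
$$

Subtract integers from the functions $\vartheta$ and pass to a subsequence. They converge uniformly to a continuous $1$-periodic real function $\vartheta_\infty$. By \eqref{cosine},
$$
\cos2\pi\vartheta_\infty(u)=\cos2\pi(u-u_1).
$$
On each of the intervals $[u_1,u_1+\frac12]$ and $[u_1+\frac12,u_1+1]$, the function $\vartheta_\infty$ is therefore linear with slope $\pm1$, and it joins two consecutive points of $\frac12\Z$. By periodicity the two slopes are opposite. So $\int_0^1\vartheta_\infty\in\frac14+\frac12\Z$, and $\|2q\rho\|\to\frac12$.\qed

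\end{document}
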